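\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ab}{\mathbf a}

\begin{document}
\title{Realization theorems for algebraic integers arising as chromatic roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An algebraic integer is a zero of the chromatic polynomial of some graph
if and only if none of its conjugates lies in
$(-\infty,0)\cup(0,1)\cup(1,32/27]$.
Every monic integer polynomial becomes, after a translation, the quotient
of a chromatic polynomial by that of a strongly chordal graph.
The $\alpha+n$ conjecture and the $n\alpha$ conjecture follow.
\end{abstract}
\maketitle

\section*{Introduction}
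A chromatic root is a complex zero of the chromatic polynomial of a finite
graph. The location of these numbers is well understood. None of them lies in
\[
\Omega=(-\infty,0)\cup(0,1)\cup(1,32/27]
\]
(\cite{Jackson}), while they are dense in $[32/27,\infty)$
(\cite{Thomassen}) and in the complex plane (\cite{Sokal}).
Density, however, does not tell whether a given number is a chromatic root.

The basic problem in the algebraic study of chromatic polynomials is to decide
which algebraic integers are chromatic roots. Two conjectures in this
direction are stated by Cameron and Morgan \cite{CM}.
(The $\alpha+n$ conjecture says that, for every algebraic integer $\alpha$,
there is a positive integer $n$ such that $\alpha+n$ is a chromatic root.
The $n\alpha$ conjecture says that every positive integer multiple of a
chromatic root is a chromatic root.)
The best results known to us are the following. The first conjecture holds in
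degree $2$ (\cite{CM}) and in degree $3$ (\cite{Bohn1}), and the second holds
for a dense set of chromatic roots (\cite{Bohn2}). The single number
$(5+\sqrt5)/2$ was shown to be a chromatic root in \cite{HR}. Galois groups
of chromatic polynomials are studied in \cite{CM} and \cite{Morgan}.

Our method has an analogue in the classification of the $f$-vectors of clique
complexes of chordal graphs by Herzog, Hibi, Murai, Trung and Zheng
\cite{HHMTZ}. There a complex is built leaf by leaf, and each leaf contributes
an explicit term to a polynomial. Gluing along nested faces of one large facet
allows these terms to be prescribed, so that realization becomes a question of
positivity. For the chromatic polynomial, a new vertex joined to a clique of
size $e$ contributes the factor $x-e$, in which each new edge accounts for a
summand $-1$. We replace these edges by arbitrary graphs. The factor remains a
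sum with one term for each of them, and realization is again a question of
positivity, this time in a number field.

In this way we determine all chromatic roots (Theorem \ref{roots}), and we
show that, up to translation and up to the linear factors coming from chordal
graphs, every monic integer polynomial is chromatic
(Theorem \ref{quotients}). Section $2$ contains the proofs. The two
conjectures are deduced in Section $3$.

\section{Realization theorems}
All graphs are finite and simple. The {\em chromatic polynomial} $P(G,x)$ of a
graph $G$ is the polynomial whose value at a positive integer $x$ is the
number of proper colorings of $G$ with $x$ available colors. It is monic and
has integer coefficients. For the complete graph $K_m$ it is
\[
(x)_m=x(x-1)\cdots(x-m+1).
\]
The characteristic polynomial of a loopless matroid is also monic with integer
coefficients. For the cycle matroid of $G$ it differs from $P(G,x)$ by a power
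of $x$.

A graph is {\em chordal} if it has no induced cycle of length $\geq4$.
Equivalently, its vertices can be ordered so that the earlier neighbors of
each vertex form a clique. A chordal graph is {\em strongly chordal} if each
even cycle of length $\geq6$ has a chord which cuts it into two even cycles.
The {\em conjugates} of an algebraic number are the complex zeros of its
minimal polynomial over $\QQ$, the number itself included.

Our two main results are as follows.

\begin{Theorem}
\label{roots}
For a complex number $\alpha\neq0$, the following are equivalent:

(i) $\alpha$ is a zero of the characteristic polynomial of a loopless matroid;

(ii) $\alpha$ is a zero of the chromatic polynomial of a graph;

(iii) $\alpha$ is an algebraic integer, and no conjugate of $\alpha$ lies in
\[
\Omega=(-\infty,0)\cup(0,1)\cup(1,32/27].
\]
\end{Theorem}

\begin{Theorem}
\label{quotients}
Let $p\in\ZZ[x]$ be monic of positive degree. For every sufficiently large
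integer $n$, there are a graph $G$ and a strongly chordal graph $H$ such that
\[
P(G,x)=p(x-n)\,P(H,x).
\]
\end{Theorem}

Theorem \ref{roots} rests on Lemmata \ref{leaf}, \ref{local} and
\ref{global}, and Theorem \ref{quotients} on Lemmata \ref{chordal},
\ref{nested} and \ref{fvector}.

\section{Chromatic polynomials of cliques with a weighted leaf}
We first translate \cite[Theorem 1.1]{HHMTZ} into the language of colorings.
That theorem says that a sequence $(f_0,\ldots,f_{d-1})$ of positive integers
is the $f$-vector of the clique complex of a strongly chordal graph if and
only if the integers $b_1,\ldots,b_d$ given by
\begin{equation}
\label{bvector}
\sum_{i=1}^d f_{i-1}(x-1)^{i-1}=\sum_{i=1}^d b_ix^{i-1}
\end{equation}
are all positive.

\begin{Lemma}
\label{chordal}
A monic polynomial whose set of zeros is $\{0,1,\ldots,d-1\}$ is the chromatic
polynomial of a strongly chordal graph.
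\end{Lemma}

\begin{proof}
Let $b_i>0$ be the multiplicity of the zero $i-1$. The integers $f_i$
determined by (\ref{bvector}) are positive, so they form the $f$-vector of the
clique complex of a strongly chordal graph $H$. Order the vertices of $H$ so
that the earlier neighbors of each vertex $v$ form a clique, say of size
$e_v$. Counting the nonempty cliques by their last vertex gives
$\sum_i f_{i-1}x^{i-1}=\sum_v(1+x)^{e_v}$. Hence exactly $b_i$ vertices have
$e_v=i-1$. Coloring the vertices in order gives
$P(H,x)=\prod_v(x-e_v)=\prod_i(x-i+1)^{b_i}$.
\end{proof}

A {\em network} is a graph $\Gamma$ with two distinct marked vertices, its
{\em terminals}. Suppose that $x\geq2$ colors are available and that the
colors of the terminals are prescribed. Let $s_\Gamma(x)$, respectively
$d_\Gamma(x)$, be the number of proper colorings of $\Gamma$ when the two
prescribed colors are the same, respectively different.

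If $\Gamma^+$ is obtained from $\Gamma$ by making the terminals adjacent, then
\begin{equation}
\label{denominator}
x(x-1)\,d_\Gamma(x)=P(\Gamma^+,x).
\end{equation}
Likewise $x\,s_\Gamma(x)$ is zero if the terminals are adjacent, and otherwise
it is the chromatic polynomial of the graph obtained by identifying them.
Thus $s_\Gamma,d_\Gamma\in\ZZ[x]$. The {\em weight} of $\Gamma$ is the
rational function $y_\Gamma=s_\Gamma/d_\Gamma$. A single edge has weight $0$,
and two isolated terminals have weight $1$.

\begin{Lemma}
\label{leaf}
For any networks $\Gamma_1,\ldots,\Gamma_m$, there is a graph $G$ with
\begin{equation}
\label{additive}
P(G,x)=(x)_m\,\prod_{i=1}^m d_{\Gamma_i}(x)\cdot
\Bigl(x+\sum_{i=1}^m\bigl(y_{\Gamma_i}(x)-1\bigr)\Bigr).
\end{equation}
\end{Lemma}

\begin{proof}
Take a clique $\{u_1,\ldots,u_m\}$ and one more vertex $v$. For each $i$,
attach a copy of $\Gamma_i$ with terminals $u_i$ and $v$, all its other
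vertices being new. Let $x$ be a large integer. The clique has $(x)_m$
colorings; fix one of them. Since the $u_i$ have distinct colors, the color of
$v$ agrees with that of at most one $u_i$. For each of the $x-m$ unused colors
of $v$, there are $\prod_jd_{\Gamma_j}(x)$ ways to finish. If $v$ has the
color of $u_i$, there are $s_{\Gamma_i}(x)\prod_{j\neq i}d_{\Gamma_j}(x)$
ways. Adding these numbers gives (\ref{additive}).
\end{proof}

We need three standard operations on networks. The {\em parallel composition}
of two networks identifies their first terminals and their second terminals,
a repeated edge being discarded. It multiplies both $s$ and $d$, and hence
multiplies the weights.

The {\em series composition} identifies the second terminal of one network
with the first terminal of the other, and keeps the two remaining terminals.
Summing over the color of the middle vertex, we find
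$s=s_1s_2+(x-1)d_1d_2$ and $d=s_1d_2+d_1s_2+(x-2)d_1d_2$. In particular, two
copies of a network of weight $y$ in series have weight
\begin{equation}
\label{series}
\frac{y^2+x-1}{2y+x-2}=1+\frac{(y-1)^2}{2y+x-2}.
\end{equation}
Both $s-d$ and $s+(x-1)d$ are multiplicative under series composition. For a
path with $\ell$ edges whose ends are the terminals, they equal $(-1)^\ell$
and $(x-1)^\ell$. Its weight is therefore
\begin{equation}
\label{path}
1+\frac{x}{(1-x)^\ell-1}.
\end{equation}

The {\em $m$-fold cone} of $\Gamma$ adds a clique of size $m$ which is joined
to all vertices of $\Gamma$. Coloring this clique first gives
$s=(x-1)_m\,s_\Gamma(x-m)$ and $d=(x-2)_m\,d_\Gamma(x-m)$. So its weight is
\begin{equation}
\label{cone}
\frac{x-1}{x-m-1}\;y_\Gamma(x-m).
\end{equation}

Suppose that $z\in\CC$ is not a chromatic root. Then $d_\Gamma(z)\neq0$ for
every $\Gamma$ by (\ref{denominator}), and we can define
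\[
Y(z)=\{\,y_\Gamma(z):\Gamma\text{ is a network}\,\}.
\]
This set contains $0$, $1$ and $(z-1)/(z-2)$, and it is closed under
multiplication. The formula for $d$ in a series composition shows that
$2y+z-2\neq0$ for all $y\in Y(z)$.

The constructions in the next lemma are known. The first case follows Sokal
\cite{Sokal}, the second appears in Goldberg and Jerrum \cite{GJ}, and the
third is the iteration behind the constant $32/27$ in \cite{Jackson} and
\cite{Thomassen}. We prove the statement in the form we need.

\begin{Lemma}
\label{local}
Suppose that $z$ is not a chromatic root, and that $z$ is either nonreal or an
irrational real number greater than $32/27$. Then $Y(z)$ contains a number of
absolute value $>1$. If $z$ is real, then $Y(z)$ also contains a negative
number.
\end{Lemma}

\begin{proof}
{\em Case 1: $z$ is not real.}
Choose an integer $m\geq1$ such that $w=z-m$ satisfies $|1-w|>1$. Put
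\[
\varepsilon_\ell=\frac{w}{(1-w)^\ell-1}=w(1-w)^{-\ell}(1+o(1))
\qquad(\ell\to\infty).
\]
Since $1-w$ is not real, the multiples of its argument in $\RR/2\pi\ZZ$ either
are dense or form a cyclic group of order at least $3$. In both cases the
argument of $w(1-w)^{-\ell}$ lies in $[-\pi/3,\pi/3]$ for infinitely many
$\ell$. Hence $\varepsilon_\ell$ has positive real part for some $\ell$, and
then $|1+\varepsilon_\ell|>1$. Take $j$ paths of length $\ell$ in parallel and
form the $m$-fold cone. By (\ref{path}) and (\ref{cone}), its weight at $z$ is
\[
\frac{z-1}{z-m-1}\,(1+\varepsilon_\ell)^j,
\]
which has absolute value $>1$ for large $j$.

{\em Case 2: $z>2$.}
Let $m=\lfloor z\rfloor$. The $m$-fold cone of two isolated terminals has
weight $(z-1)/(z-m-1)<-1$ at $z$.

{\em Case 3: $32/27<z<2$.}
The element $(z-1)/(z-2)$ of $Y(z)$ is negative. Assume, to get a
contradiction, that $Y(z)\subset[-1,1]$. Put $c=z-1$, so that $5/27<c<1$.
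By (\ref{series}), each $y\in Y(z)$ with $y\neq1$ satisfies $2y<1-c$, and then
\[
-\psi(y)\in Y(z),\qquad\text{where }\psi(y)=\frac{y^2+c}{1-c-2y}.
\]
The function $\psi$ is positive and strictly increasing on $[0,(1-c)/2)$.

Let $0\leq r<1$ and $-r\in Y(z)$. Then $r^2\in Y(z)$, so
$0<1-c-2r^2<1$ and $-\psi(r^2)\in Y(z)$. Since
$r^3+r^2-r+\frac5{27}=(r-\frac13)^2(r+\frac53)\geq0$, we have
\[
\psi(r^2)-r=\frac{(1+r)(r^3+r^2-r+c)}{1-c-2r^2}\geq c-\frac5{27}>0.
\]
Starting from $r=0$ and iterating $r\mapsto\psi(r^2)$, we therefore reach a
number $r\in[0,1)$ with $-r\in Y(z)$ and $\psi(r^2)\geq1$. Our assumption
forces $\psi(r^2)=1$, so $-1\in Y(z)$. Moreover $r\neq0$, because
$\psi(0)=c/(1-c)$ is irrational. Now $r=(-1)(-r)$ belongs to $Y(z)$. Thus
$r^2<r<(1-c)/2$, and $Y(z)$ contains $-\psi(r)<-\psi(r^2)=-1$. This is a
contradiction.
\end{proof}

Lemma \ref{local} treats one conjugate at a time, and it gives only
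inequalities. The following lemma turns these into exact equations. Its first
step is the usual fixed point proof of the Perron--Frobenius theorem.

\begin{Lemma}
\label{global}
Let $K$ be a number field. Let $Y\subset K$ be closed under multiplication and
contain $0$, $1$ and an element $\theta\neq0$ with $K=\QQ(\theta)$. Suppose
that

(a) for each embedding $\sigma\colon K\to\RR$, there is $y\in Y$ with
$\sigma(y)<0$;

(b) for each embedding $\sigma\colon K\to\CC$, there is $y\in Y$ with
$|\sigma(y)|>1$.

\noindent
Then every element of the ring $\ZZ[Y]$ can be written as
$\sum_{i=1}^m(y_i-1)$ with $m\geq0$ and $y_1,\ldots,y_m\in Y$.
\end{Lemma}

\begin{proof}
Let $V=K\otimes_\QQ\RR$, and let $C$ be the convex hull of $Y$ in $V$. Note
that $yC\subset C$ for all $y\in Y$.

First we show that $0$ is an interior point of $C$. Otherwise some nonzero
linear form on $V$ is nonnegative on $Y$. Let $k=[K:\QQ]$ and
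$e=1+\theta+\cdots+\theta^{k-1}$. The basis $1,\theta,\ldots,\theta^{k-1}$ of
$V$ lies in $Y$, so every such form is positive at $e$. For the same reason,
the nonempty convex set
\[
\Lambda=\{\lambda\in V^*:\lambda\geq0\text{ on }Y,\ \lambda(e)=1\}
\]
is compact. For $\lambda\in\Lambda$, the form $\xi\mapsto\lambda(\theta\xi)$
is again nonzero and nonnegative on $Y$. Dividing it by $\lambda(\theta e)$
defines a continuous map $\Lambda\to\Lambda$. By Brouwer's theorem, there are
$\lambda\in\Lambda$ and $\rho>0$ with $\lambda(\theta\xi)=\rho\lambda(\xi)$
for all $\xi\in V$. Hence $\lambda(g(\theta))=g(\rho)\lambda(1)$ for all
$g\in\QQ[x]$. It follows that $\lambda(1)>0$, and that $\lambda/\lambda(1)$
restricts to an embedding $K\to\RR$ which is nonnegative on $Y$. This
contradicts (a).

Next we show that $C=V$. The algebra $V$ is a product of fields $V_\sigma$,
each isomorphic to $\RR$ or $\CC$, where $K$ acts on $V_\sigma$ through an
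embedding $\sigma$. Regard $V_\sigma$ as a subspace of $V$. By the first step,
$C$ contains a ball $B$ of $V_\sigma$ centered at $0$. Choose $y$ as in (b).
The balls $y^jB$, $j\geq0$, lie in $C$ and exhaust $V_\sigma$. So the convex
set $C$ contains every $V_\sigma$, and $C=V$.

Finally, let $S$ be the set of all finite sums of elements of $Y-1$, and let
$y\in Y$. By Carath\'eodory's theorem, $2-y$ is a convex combination
$\sum_i\mu_iy_i$ of affinely independent elements of $Y$. The $\mu_i$ are the
unique solution of a linear system over $\QQ$, so they are rational. If
$D\geq1$ is a common denominator, then
$D(1-y)=\sum_iD\mu_i(y_i-1)\in S$. Hence
\[
1-y=D(1-y)+(D-1)(y-1)\in S.
\]
Thus $S$ is an additive group. It contains $0-1$, and therefore contains $Y$.
Since $Y$ is closed under multiplication and contains $1$, its integer span is
$\ZZ[Y]$. Hence $\ZZ[Y]\subset S$.
\end{proof}

For Theorem \ref{quotients} we must also control the factors $d_{\Gamma_i}$
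in (\ref{additive}). We do this by attaching only cliques, and by joining them
to nested faces of one large clique, as in \cite[Lemma 2.3]{HHMTZ}. In what
follows, a product over $a\in\ab$ runs over the entries of the sequence $\ab$,
counted with multiplicity.

\begin{Lemma}
\label{nested}
Let $M\geq2$ be an integer, and let $\ab_1,\ldots,\ab_m$ be nonempty finite
sequences of integers $\geq M$, where $m\geq1$. Let $N$ be an integer larger
than all their entries, and put $t=x-N$. Then there is a graph $G$ with
\[
P(G,x)=(x)_{N-M+m}\,\prod_{i=1}^m\prod_{a\in\ab_i}(t+a-1)_a\cdot L(t),
\]
where
\[
L(t)=t+M+\sum_{i=1}^m\Bigl(\prod_{a\in\ab_i}\bigl(1+\tfrac at\bigr)-1\Bigr).
\]
\end{Lemma}

\begin{proof}
Put $R=N-M$. Take a clique $\{w_1,\ldots,w_R,u_1,\ldots,u_m\}$ and a vertex
$v$ adjacent to $w_1,\ldots,w_R$. For each $i$ and each entry $a$ of $\ab_i$,
add a new clique of size $a$, and join all its vertices to
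\[
v,\quad u_i,\quad w_1,\ldots,w_{N-1-a}.
\]
This makes sense because $0\leq N-1-a<R$.

Let $x$ be a large integer. The first clique has $(x)_{R+m}$ colorings. The
vertex $v$ then receives either one of the $x-R-m=t+M-m$ unused colors, or the
color of exactly one $u_i$. Consider the new clique belonging to an entry $a$
of $\ab_i$. If $v$ and $u_i$ have different colors, its outside neighbors use
$N+1-a$ colors, and it has $(t+a-1)_a$ colorings. Otherwise they use $N-a$
colors, and it has
\[
(t+a)_a=\bigl(1+\tfrac at\bigr)(t+a-1)_a
\]
colorings. Summing over the color of $v$ gives the formula.
\end{proof}

The polynomial $\prod_{a\in\ab}(1+a\tau)$ counts the cliques of a complete
multipartite graph by size. Prescribing $L(t)$ is thus a realization problem
for $f$-vectors of clique complexes of disjoint unions of such graphs. We
solve it from the top coefficient downwards.

\begin{Lemma}
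\label{fvector}
Let $p\in\ZZ[x]$ be monic of degree $k\geq2$. For a positive integer $u$,
write
\[
p(t+u)=t^k+Mt^{k-1}+\sum_{j=1}^{k-1}c_jt^{k-1-j}.
\]
If $u$ is large enough, then $M\geq2$, all $c_j$ are positive, and there are
nonempty finite sequences $\ab_1,\ldots,\ab_m$ of integers $\geq M$ with
\begin{equation}
\label{target}
\sum_{i=1}^m\Bigl(\prod_{a\in\ab_i}(1+a\tau)-1\Bigr)
=\sum_{j=1}^{k-1}c_j\tau^j.
\end{equation}
\end{Lemma}

\begin{proof}
Let $A$ and $j$ be positive integers. We claim that every integer
$c\geq(4A)^j$ is a sum of products, each consisting of $j$ integers $\geq A$.
This is clear for $j=1$. For $j>1$, choose $a\equiv c\pmod A$ with
$A\leq a<2A$. Then $c=a(A+1)^{j-1}+Ac'$ for an integer
\[
c'\geq(4^j-2^j)A^{j-1}\geq(4A)^{j-1},
\]
and the claim follows by applying the induction hypothesis to $c'$.

Now fix $p$ and let $u\to\infty$. We have
\[
M=ku+O(1),\qquad c_j=\Bigl(\binom k{j+1}+o(1)\Bigr)u^{j+1}.
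\]
Put $A=\lfloor u^{1+1/k}\rfloor$. Then $A\geq M\geq2$ for large $u$, and
$(4A)^j=o(u^{j+1})$ for $1\leq j\leq k-1$.

For $j=k-1,\ldots,1$ in turn, we choose sequences of length $j$ with entries
$\geq A$. We require that the sum of their products is at most $c_j$, and that
the coefficient of $\tau^j$ in (\ref{target}) is correct once they are added.
Shorter sequences do not affect this coefficient.

Suppose that all lengths $l>j$ have been treated. A sequence of length $l$
with product $q$ contributes at most $\binom lj q/A^{l-j}$ to the coefficient
of $\tau^j$. So the sequences already chosen contribute at most
\[
\sum_{l=j+1}^{k-1}\frac{2^kc_l}{A^{l-j}}=O(u^{j+1-1/k}).
\]
For large $u$, the amount $c$ which is still missing therefore satisfies
$(4A)^j\leq c\leq c_j$. The claim supplies the required sequences of
length $j$.
\end{proof}

We are ready to prove the two theorems.

\begin{proof}[Proof of Theorem \ref{roots}]
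((ii) $\Rightarrow$ (i))
Since $\alpha\neq0$, it suffices to take the cycle matroid of the graph.

((i) $\Rightarrow$ (iii))
The characteristic polynomial is monic with integer coefficients. Hence
$\alpha$ is an algebraic integer, and all its conjugates are zeros of the same
polynomial. By the theorem of Edwards, Hierons and Jackson \cite{EHJ}, which
extends \cite{Jackson}, the characteristic polynomial of a loopless matroid
has no zero in $(-\infty,1)\cup(1,32/27]$.

((iii) $\Rightarrow$ (ii))
If $\alpha$ is rational, then it is a positive integer, and it is a zero of
$P(K_{\alpha+1},x)$. Let $\alpha$ be irrational, and assume that it is not a
chromatic root. Then no conjugate of $\alpha$ is a chromatic root. Each real
conjugate is irrational and lies outside $\Omega$, so it exceeds $32/27$. Thus
Lemma \ref{local} applies to every conjugate of $\alpha$.

Put $K=\QQ(\alpha)$, $Y=Y(\alpha)$ and $\theta=(\alpha-1)/(\alpha-2)$. Then
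$0\neq\theta\in Y\subset K$ and $K=\QQ(\theta)$. Weights have rational
coefficients, so $\sigma(Y)=Y(\sigma(\alpha))$ for each embedding $\sigma$ of
$K$. Hence all hypotheses of Lemma \ref{global} hold.

The number $\beta=\alpha-2$ satisfies a monic equation over $\ZZ$, say of
degree $k$. Dividing this equation by $\beta^{k-1}$ shows that
$\beta\in\ZZ[1/\beta]$. Since $1/\beta=\theta-1$, we get $-\alpha\in\ZZ[Y]$.
By Lemma \ref{global}, there are networks $\Gamma_1,\ldots,\Gamma_m$ with
\[
\alpha+\sum_{i=1}^m\bigl(y_{\Gamma_i}(\alpha)-1\bigr)=0.
\]
The graph $G$ of Lemma \ref{leaf} then has $P(G,\alpha)=0$, contrary to our
assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quotients}]
If $p=x-c$, take $G=K_{n+c+1}$ and $H=K_{n+c}$. So let $p$ have degree
$k\geq2$. Fix $u$, $M$ and $\ab_1,\ldots,\ab_m$ as in Lemma \ref{fvector}.
Let $n$ be any integer for which $N=n+u$ exceeds all entries of these
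sequences, and let $G$ be the graph of Lemma \ref{nested}. By (\ref{target})
with $\tau=1/t$,
\[
L(t)=\frac{p(t+u)}{t^{k-1}}=\frac{p(x-n)}{t^{k-1}}.
\]
Hence $P(G,x)=p(x-n)\,Q(x)$, where
\[
Q(x)=(x)_{N-M+m}\cdot\frac1{t^{k-1}}\prod_{i=1}^m\prod_{a\in\ab_i}(t+a-1)_a.
\]
Since $c_{k-1}>0$, some $\ab_i$ has at least $k-1$ entries. Each factor
$(t+a-1)_a$ is divisible by $t$. Thus $Q$ is a monic polynomial divisible by
$(x)_{N-M+m}$.

The zeros of $(x)_{N-M+m}$ are $0,1,\ldots,N-M+m-1$. The zeros of
$(t+a-1)_a$, as a polynomial in $x$, are $N-a+1,\ldots,N$, and
$N-a+1\leq N-M+m$. Division by $t^{k-1}$ affects only the largest zero $N$ of
the double product. So the zeros of $Q$ form an interval of integers starting
at $0$. By Lemma \ref{chordal}, we have $Q=P(H,x)$ for a strongly chordal
graph $H$.
\end{proof}

\begin{Remark}
Lemma \ref{leaf} also yields small examples. Take five paths of length $4$.
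For each of them $d=((x-1)^4-1)/x$ and $s=d+1$. The resulting graph has $21$
vertices, and its chromatic polynomial is
\[
(x)_5\,d^4\,\bigl((x-1)^4+4\bigr)=(x)_5\,d^4\,(x^2+1)(x^2-4x+5).
\]
In particular $\sqrt{-1}$ is a chromatic root.
\end{Remark}

\section{Translates and multiples of chromatic roots}
Parts (a) and (b) below establish the $\alpha+n$ conjecture, with the exact
range of $n$, and the $n\alpha$ conjecture. For a rational integer $\alpha$,
the first conjecture is trivial.

\begin{Theorem}
\label{conjectures}
(a) Let $\alpha$ be an irrational algebraic integer and $n\in\ZZ$. If $\alpha$
has no real conjugate, then $\alpha+n$ is a chromatic root. Otherwise, let
$\alpha_0$ be its smallest real conjugate. Then $\alpha+n$ is a chromatic root
if and only if $\alpha_0+n>32/27$.

(b) If $\alpha$ is a chromatic root, then so is $n\alpha$ for every positive
integer $n$.

(c) Every finite Galois extension of $\QQ$ is the splitting field of a
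chromatic polynomial.
\end{Theorem}

\begin{proof}
By Theorem \ref{roots}, an irrational algebraic integer is a chromatic root
precisely when all its real conjugates exceed $32/27$. This gives (a). The
condition is preserved under multiplication by a positive integer. Since the
rational chromatic roots are the nonnegative integers, (b) follows.

For (c), write the given field as the splitting field of a monic polynomial
$p\in\ZZ[x]$ of positive degree, and apply Theorem \ref{quotients}. All zeros
of $P(H,x)$ are integers, so $P(G,x)$ has the same splitting field as $p$.
\end{proof}

For instance, $(5+\sqrt5)/2$ is a chromatic root because its other conjugate
is $1.38\ldots>32/27$, in agreement with \cite{HR}. By (c), the Galois groups
of chromatic polynomials are exactly the finite groups which occur as Galois
groups over $\QQ$. Taking disjoint unions in Theorem \ref{roots}, we also see
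that a monic polynomial $p\in\ZZ[x]$ divides some chromatic polynomial if and
only if it has no zero in $\Omega$.

The translation in Theorem \ref{quotients} cannot be omitted when $p$ has a
zero in $\Omega$. We do not know whether it can be omitted in all other cases.
Our graphs contain large cliques in general, so the method does not determine
the chromatic roots of planar graphs or of bipartite graphs.

\end{document}
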